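\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sph{\mathbb{S}}
\def\Hm{\mathcal{H}}
\def\T{\mathcal{T}}
\def\bM{\mathbf{M}}
\def\bQ{\mathbf{Q}}
\def\eps{\varepsilon}
\def\SLA{\mathcal{SLA}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title[Monotone kernels]{Principal values and rectifiability for singular integrals with monotone kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
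Mattila and Preiss asked for which odd kernels the existence of principal values forces a measure with positive lower and finite upper density to be rectifiable. We prove that it does, in every dimension and codimension, if the angular part of the kernel is a strongly monotone $C^1$ map of the sphere. For smooth kernels we remove the lower density assumption in dimension at most one, in codimension at most one, and in all dimensions under an explicit pinching condition. This covers every smooth odd diffeomorphism of the circle. In the other direction, we exhibit a nowhere vanishing harmonic cubic kernel in $\R^5$ whose principal values exist on sets of every dimension $s\in(0,2)$, including a purely unrectifiable set of dimension one.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns what the convergence of one singular integral says about the geometry of a measure when the kernel has no algebraic structure.

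Let $d\geq2$ and $0<s<d$. A \emph{kernel} is an odd, one-homogeneous map $\Omega$ on $\R^d$ that is $C^1$ away from the origin. We call it \emph{smooth} if it is $C^\infty$ there. Put $K(x)=\Omega(x)/|x|^{s+1}$. For a finite measure $\mu$ we consider the principal value
\begin{equation}\label{pv}
\lim_{\eps\to0}\int_{|x-y|>\eps}K(x-y)\,d\mu(y)
\end{equation}
and the densities
$$\overline D_\mu(x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s},\qquad \underline D_\mu(x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{r^s}.$$
Jaye and Merch\'an \cite{JM1} isolated the following local condition.

\begin{definition}
The kernel $\Omega$ has \emph{small local action} on $\mu$ if, for $\mu$-almost every $x$ and every radial\footnote{In \cite{JM1} a fixed family of Lipschitz cut-offs is used. At a point of finite upper density, both versions say that the origin is a symmetric point of every tangent measure.} $\phi\in C_c^\infty(\R^d)$,
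\begin{equation}\tag{$\SLA$}
\lim_{r\to0}\frac1{r^{s+1}}\int\Omega(x-y)\,\phi\Bigl(\frac{x-y}{r}\Bigr)\,d\mu(y)=0 .
\end{equation}
\end{definition}

If $\overline D_\mu<\infty$ and \eqref{pv} exists $\mu$-almost everywhere, then $(\SLA)$ holds \cite[Proposition A.1]{JM1}.

The Riesz kernel $\Omega(x)=x$ is well understood. Mattila \cite{M2} and Mattila and Preiss \cite{MP} proved that the existence of \eqref{pv} implies rectifiability when the lower density is positive and finite. Tolsa \cite{T1} proved the same when $0<\overline D_\mu<\infty$, and Ruiz de Villa and Tolsa \cite{RVT} showed that $s$ must then be an integer. Mattila and Preiss \cite[Remark 4.4(2)]{MP} asked which other kernels behave in this way.

Most answers have relied on the algebraic form of the kernel. Huovinen \cite{H1} treated the planar kernels $z^k/|z|^{k-1}$, $k$ odd, under a lower density assumption, which was removed in \cite{JM2}. The kernels of \cite{CMPT} admit a curvature method, and those of \cite{CGTW} are modelled on linear images of the Riesz kernel. For $d-1<s<d$, non-degenerate real analytic kernels are treated in \cite[Theorem 1.6]{JM1}. The work closest to ours is that of Villa \cite{V}. He took $d=2$ and $s=1$, assumed positive lower density, and allowed any $C^2$ kernel that restricts to a bi-Lipschitz map of the circle with constant close to $1$. Whether the lower density assumption is needed there is asked in both \cite{V} and \cite{JM2}.

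We show that one inequality can replace all of this structure.

\begin{definition}
A kernel $\Omega:\R^d\to\R^d$ is \emph{monotone} if there is $\kappa>0$ such that
\begin{equation}\label{mono}
(\Omega(x)-\Omega(y))\cdot(x-y)\geq\kappa|x-y|^2\quad\text{for all }x,y\in\Sph^{d-1}.
\end{equation}
We then write $\Lambda=\max_{x\in\Sph^{d-1}}x\cdot\Omega(x)$.
\end{definition}

On the sphere, $\Omega$ may be the identity plus any odd $C^1$ map with Lipschitz constant less than $1$. It may also be the gradient of any $C^2$ norm with positively curved unit sphere. In the plane, every odd $C^1$ diffeomorphism of the circle becomes monotone after composition with an orthogonal map, see Appendix \ref{circle}.

\begin{thm}[Positive lower density]\label{thmA}
Let $\Omega$ be a monotone kernel and $s\in(0,d)$. Let $\mu$ be a non-zero measure with $0<\underline D_\mu\leq\overline D_\mu<\infty$ $\mu$-almost everywhere. Then $(\SLA)$ holds if and only if $s\in\Z$ and $\mu$ is $s$-rectifiable.
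\end{thm}

Thus the question of Mattila and Preiss has a positive answer for every monotone kernel. Without a lower density bound, $(\SLA)$ does not imply rectifiability even for the Riesz kernel (see \cite{JM1,P}), and the full strength of \eqref{pv} is needed.

\begin{thm}[No lower density]\label{thmB}
Let $\Omega$ be a smooth monotone kernel, and suppose that $s\in(0,d)$ satisfies
\begin{equation}\label{range}
s\geq d-1\qquad\text{or}\qquad (s-1)\Lambda<\lfloor s\rfloor\kappa .
\end{equation}
Let $\mu$ be a finite measure with $\overline D_\mu<\infty$ $\mu$-almost everywhere.
\begin{enumerate}
\item If $s\notin\Z$, then $(\SLA)$ holds if and only if $\overline D_\mu=0$ $\mu$-almost everywhere.
\item If $s\in\Z$ and $\overline D_\mu>0$ $\mu$-almost everywhere, then \eqref{pv} exists $\mu$-almost everywhere if and only if $\mu$ is $s$-rectifiable.
\end{enumerate}
\end{thm}

The second condition in \eqref{range} is automatic for $s\leq1$. For every $s$ it holds near the Riesz kernel: for integer $s$ it suffices that $\Omega(x)-x$ have Lipschitz constant less than $1/(2s-1)$ on the sphere. We do not know whether \eqref{range} can be dropped when $1<s<d-1$. It is no restriction in the plane, or for integer $s$ in $\R^3$. In particular, for smooth kernels both the smallness and the lower density assumptions can be removed from Villa's theorem.

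\begin{cor}\label{corplane}
Let $\Omega$ restrict to a smooth odd diffeomorphism of $\Sph^1$, and let $s\in(0,2)$. Let $\mu\neq0$ be a finite measure in the plane with $0<\overline D_\mu<\infty$ $\mu$-almost everywhere. Then \eqref{pv} exists $\mu$-almost everywhere if and only if $s=1$ and $\mu$ is $1$-rectifiable.
\end{cor}

Some hypothesis on $\Omega$ is necessary, by an example of Huovinen \cite{H2} in which the kernel vanishes in some directions. In view of \cite{JM1,JM2}, one might hope that it is enough for the kernel and its Fourier multiplier to have no zeros. This is false.

\begin{thm}[A cubic kernel]\label{thmC}
There is a vector-valued, homogeneous, harmonic polynomial $\Pi$ of degree three on $\R^5$, vanishing only at the origin, for which $\Omega=\Pi/|\cdot|^2$ has the following property. For each $s\in(0,2)$ there is a probability measure $\mu$ such that $0<\overline D_\mu<\infty$ and \eqref{pv} exists at every point of $\supp\mu$. If $s=1$, then $\mu$ vanishes on all $1$-rectifiable sets.
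\end{thm}

As $\Pi$ is harmonic, the Fourier transform of the principal value distribution $\Omega/|\cdot|^{6}$ is a non-zero multiple of $\Pi/|\cdot|^3$ \cite[Chapter IV]{SW}. So this kernel satisfies the hypotheses of \cite[Theorem 1.6]{JM1}, and that theorem does not extend to all non-integer $s$.

The proofs use tangent measures and symmetric measures, as in \cite{M2,MP,JM1}. The main difficulty is to find one flat tangent measure. The usual argument touches the support with a half-space, and it fails here because $\Omega$ need not map half-spaces to half-spaces.

For Theorem \ref{thmA} we show that a symmetric measure carries a divergence-free matrix field. Blow-ups of such a field are translation invariant, as in the theory of varifolds (compare \cite{DDG}), and monotonicity produces a new invariant direction at each step. Preiss's connectedness argument \cite{P} then finishes the proof. Under the pinching condition we use a trace computation of the kind found in \cite{MP,RVT}. In codimension at most one we use an energy estimate, which replaces the analyticity in \cite{JM1}.

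To pass from one flat tangent measure to rectifiability we follow the stopping time scheme of L\'eger \cite{L}, which was adapted to principal values in \cite{T1,JM2}. The iteration of a compact model measure in Theorem \ref{thmC} follows Jaye and Nazarov \cite{JN}. Our model is the Veronese surface.

\section{Preliminaries and notation}

\subsection{Functions and constants}
\begin{itemize}
\item $\mathcal R$ is the set of radial functions in $C_c^\infty(\R^d)$. We fix a non-negative $\phi_0\in\mathcal R$, supported in $B(0,1)$, with $\phi_0(0)>0$, and put $G=\Omega\phi_0$.
\item $\chi$ is a smooth radial function equal to $0$ on $B(0,1)$ and to $1$ outside $B(0,2)$.
\item $P_V$ is the orthogonal projection onto a subspace $V$, and $B_V(p,r)$ is a ball in $V$. The matrix $a\otimes b$ sends $z$ to $(b\cdot z)a$.
\item $\widehat f(\xi)=\int e^{-i\xi\cdot z}f(z)\,dz$.
\item Constants in $\lesssim$ and $\approx$ may depend on $d$, $s$, $\Omega$, and the density bounds of the measure at hand.
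\end{itemize}
Until Section \ref{cubic}, $\Omega$ is a monotone kernel.

\subsection{Measures}
Measures are non-negative Radon measures unless we say otherwise.
\begin{itemize}
\item $\mu_{x,r}(A)=r^{-s}\mu(x+rA)$.
\item $\Tan(\mu,a)$ is the set of weak limits of sequences $\mu_{a,r_j}$ with $r_j\to0$. It may contain the zero measure. We fix a separable metric $\rho$ for weak convergence.
\item $\nu$ has \emph{$s$-growth} if $\nu(B(x,r))\leq Cr^s$ for all $x$ and $r$. Then $\nu\lesssim\Hm^s$.
\item For $s\in\Z$, a measure is \emph{flat} if it equals $c\Hm^s|_L$ with $c>0$ and $L$ an affine $s$-plane. It is \emph{$s$-rectifiable} if it is absolutely continuous with respect to $\Hm^s$ and is carried by countably many Lipschitz images of $\R^s$.
\item $x$ is a \emph{symmetric point} of $\nu$ if $(\Omega\phi)*\nu(x)=0$ for all $\phi\in\mathcal R$. We call $\nu$ \emph{symmetric} if every point of $\supp\nu$ is a symmetric point.
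\end{itemize}

\subsection{Tangent measures}
We need a uniform version of Preiss's principle that tangents of tangents are tangents.

\begin{lemma}\label{tan}
Suppose that $\overline D_\mu<\infty$ $\mu$-almost everywhere. Every Borel set of positive measure contains a compact set $E$ of positive measure with the following properties.
\begin{enumerate}
\item There are $C_0,r_0>0$ such that $\mu(B(x,r))\leq C_0r^s$ for $x\in E$ and $r\leq r_0$.
\item If $x_j\in E$, $x_j\to a$ and $r_j\to0$, then all subsequential limits of $\mu_{x_j,r_j}$ belong to $\Tan(\mu,a)$.
\end{enumerate}
Moreover, for $\mu$-almost every $a$, the set $\T=\Tan(\mu,a)$ is compact and satisfies:
\begin{enumerate}
\setcounter{enumi}{2}
\item If $\nu\in\T$, $z\in\supp\nu\cup\{0\}$ and $t>0$, then $\nu_{z,t}\in\T$. Every $\nu\in\T$ has $s$-growth.
\item If $(\SLA)$ holds, then every $\nu\in\T$ is symmetric and has $0$ as a symmetric point.
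\item If $\underline D_\mu(a)>0$, then every $\nu\in\T$ has $0\in\supp\nu$, and $\nu(B(z,r))\approx r^s$ for $z\in\supp\nu$ and $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We obtain (1) by passing to a subset. Let $(\nu_i)$ be a dense sequence of measures. If $\overline D_\mu(x)<\infty$, then the Borel functions $\inf_{t<1/k}\rho(\mu_{x,t},\nu_i)$ increase, as $k\to\infty$, to
$$u_i(x)=\rho(\nu_i,\Tan(\mu,x)).$$
By the theorems of Egorov and Lusin, we may choose $E$ so that for each $i$ this convergence is uniform on $E$ and $u_i|_E$ is continuous. A limit $\nu$ as in (2) then satisfies $\rho(\nu,\nu_i)\geq u_i(a)$ for all $i$. Letting $\nu_i$ approach $\nu$ gives $\nu\in\Tan(\mu,a)$.

Almost every $a$ is a density point of such a set $E$, so that $\mu(B(a,r)\setminus E)=o(r^s)$. If $\mu_{a,r_j}\to\nu$ and $z\in\supp\nu\cup\{0\}$, there are therefore $x_j\in E$ with $(x_j-a)/r_j\to z$. Then $\mu_{x_j,tr_j}\to\nu_{z,t}$, and $\nu_{z,t}\in\T$ by (2). The density bounds and the symmetry hold at the origin by the definitions, and this invariance carries them to every point of the support.
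\end{proof}

\subsection{Basic remarks}

\begin{remark}[Reflections]\label{refl}
Applying \eqref{mono} to antipodal points and to nearby points gives
\begin{equation}\label{inf}
z\cdot\Omega(z)\geq\kappa|z|^2,\qquad u\cdot D\Omega(z)u\geq\kappa|u|^2\quad\text{for }u\perp z,\ z\neq0.
\end{equation}
Let $P$ be an orthogonal projection and $z^*=z-2Pz$. Since $|z^*|=|z|$, we have $\Omega(z)\cdot Pz+\Omega(z^*)\cdot Pz^*\geq2\kappa|Pz|^2$. The function $\Omega(z)\cdot Pz$ is even. Hence
\begin{equation}\label{avg}
\int\Omega(z)\cdot Pz\,d\lambda(z)\geq\kappa\int|Pz|^2\,d\lambda(z)
\end{equation}
for each compactly supported measure $\lambda$ invariant under $z\mapsto z^*$ or under $z\mapsto-z^*$. Taking $P$ to be the normal projection, we see that the symmetric points of a flat measure lie on its support.
\end{remark}

\begin{remark}[Derivatives]\label{deriv}
For $\phi\in\mathcal R$, the function $D(\Omega\phi)$ is even, bounded, compactly supported, and continuous away from $0$. So if $\nu$ has no atoms, then $(\Omega\phi)*\nu$ is $C^1$, and $D(\Omega\phi)*\nu_j(x_j)\to D(\Omega\phi)*\nu(x)$ whenever $\nu_j\to\nu$ and $x_j\to x$. Put
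$$\bM(\nu)=\int DG\,d\nu .$$
If $V$ is an $n$-dimensional subspace and $0\neq u\perp V$, then $\partial_u\phi_0=0$ on $V$, so $u\cdot\bM(\Hm^n|_V)u>0$ by \eqref{inf}. Thus $\bM(\Hm^n|_V)$ has rank at least $d-n$.
\end{remark}

\begin{remark}[Testing the symmetry]
Let $\nu$ be symmetric, $\psi\in C_c^\infty(\R^d)$ and $r>0$. The integral of $G((y-x)/r)$ with respect to $\nu$ in either variable vanishes when the other variable lies in $\supp\nu$. Multiplying by $\psi(y)-\psi(x)$ and integrating in both variables, we get
\begin{equation}\label{test}
\iint\frac{\psi(x+rz)-\psi(x)}{r}\,G(z)\,d\nu_{x,r}(z)\,d\nu(x)=0 .
\end{equation}
\end{remark}

\subsection{Two classical results}
Let $s=n$ be an integer. The first result is the Marstrand--Mattila criterion \cite[Theorem 5.1]{DL}.

\begin{thm}\label{MM}
Suppose that for $\mu$-almost every $a$ we have $0<\underline D_\mu(a)\leq\overline D_\mu(a)<\infty$, and that $\Tan(\mu,a)$ consists of flat measures on planes through the origin. Then $\mu$ is $n$-rectifiable.
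\end{thm}

For the second, see \cite{DS}, \cite[Chapter 20]{M1} and \cite[Chapter 2]{T2}.

\begin{thm}\label{CZ}
Let $k$ be odd, homogeneous of degree $-n$, and smooth away from $0$. Put $k_*\lambda(x)=\sup_{\eps>0}|\int_{|x-y|>\eps}k(x-y)\,d\lambda(y)|$. If $\Gamma$ is an $n$-dimensional Lipschitz graph, then $f\mapsto k_*(f\Hm^n|_\Gamma)$ is bounded on $L^2(\Hm^n|_\Gamma)$, and
$$\Hm^n(\{x\in\Gamma:k_*\lambda(x)>t\})\leq C\|\lambda\|/t$$
for every finite signed measure $\lambda$ on $\R^d$. The constants depend only on $d$, the Lipschitz constant, and bounds for finitely many derivatives of $k$ on the sphere. If $\mu$ is finite and $n$-rectifiable, then the principal value of $k*\mu$ exists $\mu$-almost everywhere.
\end{thm}

\section{Proof of Theorem \ref{thmA}}

We begin with two rigidity lemmas, neither of which uses a lower density bound.

\begin{lemma}\label{const}
Let $V$ be a $k$-plane, $1\leq k\leq d$. If $\nu=f\Hm^k|_V$ is symmetric and $f\in L^2_{\rm loc}(V)$, then $f$ is constant.
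\end{lemma}

\begin{proof}
We may assume $0\in V$.  By \eqref{test},
$$\int_V\int_V\frac{\psi(x+rz)-\psi(x)}{r}\,G(z)f(x+rz)f(x)\,dz\,dx=0 .$$
Letting $r\to0$ gives $B\int_Vf^2\nabla_V\psi\,dx=0$, where $B=\int_VG(z)\otimes z\,dz$. For a unit vector $e\in V$, \eqref{avg} with $P=e\otimes e$ shows that $e\cdot Be>0$. So $B$ is injective on $V$, and $f^2$ has zero distributional gradient.
\end{proof}

\begin{lemma}\label{liou}
Let $s=n\in\Z$, and let $\nu$ be a symmetric measure with $n$-growth. Suppose that $\bM(\nu_{0,R_j})\to L$ for some $R_j\to\infty$, where $L$ has rank at least $d-n$. Then $\nu$ is flat.
\end{lemma}

\begin{proof}
We may assume that $\nu_{0,R_j}$ converges. The limit has no atoms. If $x,y\in\supp\nu$, then $F_j=G*\nu_{0,R_j}$ vanishes at $x/R_j$ and at $y/R_j$. By Remark \ref{deriv},
$$0=\int_0^1DF_j\Bigl(\frac{y+t(x-y)}{R_j}\Bigr)(x-y)\,dt\longrightarrow L(x-y).$$
So $\nu$ is supported on an $n$-plane, where it has bounded density by the growth bound. It is non-zero because $L\neq0$. Now apply Lemma \ref{const}.
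\end{proof}

The next proposition is the main step.

\begin{prop}\label{virial}
Let $\T$ be a non-empty compact set of symmetric measures. Suppose that every $\nu\in\T$ has $0\in\supp\nu$, and that $\nu(B(x,r))\approx r^s$ and $\nu_{x,r}\in\T$ for all $x\in\supp\nu$ and $r>0$. Then $s\in\Z$ and $\T$ contains a flat measure.
\end{prop}

\begin{proof}
Choose $\nu\in\T$ and a subspace $V$, possibly $\{0\}$, such that $\nu$ is invariant under translations by $V$ and $k=\dim V$ is as large as possible. Then $\nu=\Hm^k|_V\times\nu'$, and $\nu'(B(x,r))\approx r^{s-k}$ for $x\in\supp\nu'$. Hence $k\leq s$.

If $k=s$, each point of $\supp\nu'$ is an atom of mass comparable to $1$. The origin is then isolated in $\supp\nu'$, so $\nu_{0,r}$ tends to a flat measure as $r\to0$, and we are done.

Suppose that $k<s$. Let $P=P_{V^\perp}$, and consider the uniformly bounded matrices
$$B_r(x)=\int G(z)\otimes z\,d\nu_{x,r}(z),\qquad x\in\supp\nu .$$
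The measure $\nu_{x,r}$ is invariant under translations by $V$, and therefore under $z\mapsto2Pz-z$. By \eqref{avg},
$$\tr(B_r(x)P)=\int\Omega(z)\cdot Pz\,\phi_0(z)\,d\nu_{x,r}(z)\geq\kappa\int|Pz|^2\phi_0\,d\nu_{x,r}\geq c>0 .$$
The last inequality holds because $\T$ is compact, and its members have $0$ in their support and give no mass to $V$.

Let $B$ be a weak-$*$ limit in $L^\infty(\nu)$ of $B_r$ along a sequence $r\to0$. Then $\tr(BP)\geq c$ almost everywhere, and \eqref{test} gives
$$\int B\nabla\psi\,d\nu=0\quad\text{for all }\psi\in C_c^\infty(\R^d).$$
Choose a Lebesgue point $x\in\supp\nu$ of $B$ with $\tr(B(x)P)\geq c$, and a limit $\widetilde\nu\in\T$ of $\nu_{x,r_j}$ with $r_j\to0$. Testing with $\psi((\cdot-x)/r_j)$, we obtain $B(x)\int\nabla\psi\,d\widetilde\nu=0$. So $\widetilde\nu$ is translation invariant in the direction of each row of $B(x)$. It is also invariant along $V$. Since $B(x)P\neq0$, some row lies outside $V$. This contradicts the maximality of $k$.
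\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $\mu$ is rectifiable, then for almost every $a$ the measures $\mu_{a,r}$ converge to a flat measure on a plane through the origin. Since $\Omega$ is odd, $(\SLA)$ follows.

Conversely, assume $(\SLA)$. Fix $a$ as in Lemma \ref{tan} with $\underline D_\mu(a)>0$, and put $\T=\Tan(\mu,a)$. By Proposition \ref{virial}, $s=n\in\Z$ and the compact set $\mathcal F$ of flat members of $\T$ is non-empty. By Theorem \ref{MM}, it suffices to prove that $\mathcal F=\T$.

Suppose not. By Remark \ref{deriv}, we may choose $\eps>0$ such that $\bM$ has rank at least $d-n$ on the compact set
$$\mathcal N=\{\nu\in\T:\rho(\nu,\mathcal F)\leq\eps\},$$
and $\mathcal N\neq\T$. The continuous function $u(r)=\rho(\mu_{a,r},\mathcal F)$ has lower limit $0$ and upper limit greater than $\eps$ as $r\to0$. Take $t_j\to0$ with $u(t_j)\to0$, and let $r_j$ be the largest $r<t_j$ with $u(r)=\eps$.

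Members of $\mathcal F$ are dilation invariant, so $t_j/r_j\to\infty$. A subsequential limit $\nu$ of $\mu_{a,r_j}$ therefore satisfies $\rho(\nu,\mathcal F)=\eps$ and $\nu_{0,R}\in\mathcal N$ for all $R\geq1$. By Lemma \ref{liou}, $\nu$ is flat, which is a contradiction.
\end{proof}

\section{Symmetric measures without lower regularity}

In this section we prove the following substitute for Proposition \ref{virial}.

\begin{prop}\label{flat}
Let $\Omega$ be smooth, and assume \eqref{range}. If $\nu\neq0$ is symmetric and has $s$-growth, then $s\in\Z$, and $\Tan(\nu,x)$ contains a flat measure for some $x\in\supp\nu$.
\end{prop}

\subsection{Low dimension and pinched kernels}

\begin{lemma}\label{pinch}
Suppose that $(s-1)\Lambda<\lfloor s\rfloor\kappa$. If $\nu\neq0$ is symmetric and has $s$-growth, then $s\in\Z$ and $\nu$ is flat.
\end{lemma}

\begin{proof}
Assume that $0\in\supp\nu$. Let $W$ be the linear span of $\supp\nu$, and $k=\dim W$. If $k\leq s$, then the growth bound forces $k=s$, and Lemma \ref{const} applies. So suppose that $k\geq\lfloor s\rfloor+1$.

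We first note that $\nu$ is infinite. Otherwise, take the $i$th component of \eqref{test} with $r=1$ and $\psi(x)=x_i(1-\chi(x/R))$, sum over $i$, and let $R\to\infty$. This gives $\iint G(y-x)\cdot(y-x)\,d\nu\,d\nu=0$, contrary to \eqref{inf}, as $\nu$ has no atoms.

Fix $t>s$, and for $R\geq1$ put $w_R(z)=(1+|z|^2/R^2)^{-t/2}$ and $G_R=\Omega w_R$. The number $I(R)=\int w_R\,d\nu$ is finite and tends to infinity with $R$. We have
\begin{equation}\label{DGR}
DG_R(z)=w_R(z)\Bigl[D\Omega(z)-t\,\frac{\Omega(z)\otimes z}{R^2+|z|^2}\Bigr].
\end{equation}
Fix $x\in\supp\nu$. Use the symmetry at $x$ and at $0$ with the cut-off $w_R(1-\chi(\cdot/R'))$, subtract, and let $R'\to\infty$. The integrands are dominated by $C_xw_R$, so
$$\int[G_R(y-x)-G_R(y)]\,d\nu(y)=0 .$$
By \eqref{DGR}, this integrand differs from $-DG_R(y)x$ by at most $\eps(|y|)w_R(y)$, where $\eps$ is bounded, tends to $0$ at infinity, and does not depend on $R$. Hence $(\int DG_R\,d\nu)x=o(I(R))$. By linearity this holds for each $x\in W$, and so
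$$\int\tr(P_WDG_R)\,d\nu=o(I(R))\quad\text{as }R\to\infty .$$

On the other hand, let $0\neq y\in W$ and $a=y\cdot\Omega(y)/|y|^2\in[\kappa,\Lambda]$. Since $D\Omega(y)y=\Omega(y)$, \eqref{inf} and \eqref{DGR} give
$$\tr(P_WDG_R(y))\geq w_R(y)\,[(k-1)\kappa-(t-1)a].$$
If $t$ is close to $s$, the bracket is bounded below by a positive constant. For $s<1$ this is because $t<1$, and for $s\geq1$ it follows from the hypothesis. This is a contradiction.
\end{proof}

\subsection{Codimension at most one}

\begin{lemma}\label{energy}
Let $\Omega$ be smooth and $d-1\leq s<d$. If $\nu\neq0$ is symmetric and has $s$-growth, then $\dv(\Omega\phi)*\nu(x)\neq0$ for some $\phi\in\mathcal R$ and $x\in\supp\nu$.
\end{lemma}

\begin{proof}
Suppose not. By truncation, $\dv(\Omega\phi)*\nu=0$ on $\supp\nu$ for every radial Schwartz function $\phi$. We shall prove that $\nu$ has a density in $L^2_{\rm loc}(\R^d)$. By Lemma \ref{const} the density is then constant, which is incompatible with $s$-growth. In this proof $f_r=r^{-d}f(\cdot/r)$.

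\smallskip\noindent\textbf{1.} We construct a positive definite kernel. Put
$$\phi(z)=|z|^{1-d}e^{-|z|^2},\qquad H=\dv(\Omega\phi),\qquad H^\delta=\dv\bigl(\Omega\phi\,\chi(\cdot/\delta)\bigr)$$
for $0<\delta<1$. The functions $H$ and $H^\delta$ are even, and
$$|H|+|H^\delta|+|z||\nabla H|\lesssim|z|^{1-d}e^{-|z|^2/2}.$$
Since $\int_0^\infty ue^{-u^2}\sin(\tau u)\,du=\frac{\sqrt\pi}4\tau e^{-\tau^2/4}$, polar coordinates give
$$\widehat H(\xi)=\frac{\sqrt\pi}{4}\int_{\Sph^{d-1}}(\xi\cdot\Omega(\omega))(\xi\cdot\omega)\,e^{-(\xi\cdot\omega)^2/4}\,d\omega .$$
Now use \eqref{avg}, with $P$ the projection onto the line through $\xi$, to obtain
\begin{equation}\label{Hhat}
\widehat H(\xi)\gtrsim\int_{\Sph^{d-1}}(\xi\cdot\omega)^2e^{-(\xi\cdot\omega)^2/4}\,d\omega\gtrsim\frac{|\xi|^2}{(1+|\xi|^2)^{3/2}} .
\end{equation}

\smallskip\noindent\textbf{2.} Next we localize. Let $w(x)=e^{-|x|}$ and $\lambda=w\nu$. This is a finite measure with $(d-1)$-growth. Write $\mathcal E(f)=\iint f(x-y)\,d\lambda(x)\,d\lambda(y)$. Since $H^\delta_r*\nu=0$ on $\supp\nu$,
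$$\mathcal E(H^\delta_r)=-\frac12\iint H^\delta_r(x-y)\,(w(x)-w(y))^2\,d\nu(x)\,d\nu(y).$$
Also $(w(x)-w(y))^2\leq w(x)w(y)|x-y|^2e^{|x-y|}$. Therefore
\begin{equation}\label{cacc}
|\mathcal E(H^\delta_r)|\leq\mathcal E\bigl(|z|^2e^{|z|}|H^\delta_r(z)|\bigr).
\end{equation}

\smallskip\noindent\textbf{3.} We show that
$$N(r)=\int|\widehat\lambda(\xi)|^2(1+r^2|\xi|^2)^{-1/2}\,d\xi$$
is finite for $r>0$. Choose a non-negative $\beta\in\mathcal R$, supported in $B(0,1)$, with $\widehat\beta\geq0$ and $\widehat\beta(0)=1$. The bounds in Step 1 give
$$|H*\beta_\delta-H^\delta|\lesssim\delta(\delta+|z|)^{-d}.$$
By the $(d-1)$-growth of $\lambda$, the value of $\mathcal E$ on the last function is bounded uniformly in $\delta$. So is the right side of \eqref{cacc} when $r=1$. Hence
$$\int\widehat H(\xi)\widehat\beta(\delta\xi)|\widehat\lambda(\xi)|^2\,d\xi=(2\pi)^d\mathcal E(H*\beta_\delta)$$
stays bounded as $\delta\to0$. Fatou's lemma and \eqref{Hhat} give $N(r)<\infty$.

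\smallskip\noindent\textbf{4.} Finally we show that $N$ is bounded. Let $J$ be the Bessel kernel with $\widehat J=(1+|\xi|^2)^{-1/2}$. Then $J(z)\gtrsim|z|^{1-d}e^{-2|z|}$ and $\mathcal E(J_r)=(2\pi)^{-d}N(r)$. In particular $\mathcal E(|z|^{1-d})<\infty$.

By dominated convergence, $\mathcal E(H_r^\delta)$ and $\mathcal E(H_r*\beta_\delta)$ both tend to $\mathcal E(H_r)$ as $\delta\to0$. For $r\leq1$ we have $|z|^2e^{|z|}|H^\delta_r|\lesssim r^2J_r$. Thus \eqref{Hhat}, Fatou's lemma and \eqref{cacc} yield
$$-rN'(r)=\int\frac{r^2|\xi|^2\,|\widehat\lambda(\xi)|^2}{(1+r^2|\xi|^2)^{3/2}}\,d\xi\lesssim\mathcal E(H_r)\lesssim r^2N(r).$$
Integrating, $N(r)\lesssim N(1)$ for $0<r\leq1$. Hence $\widehat\lambda\in L^2$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
By Lemma \ref{pinch}, we may assume that $s\geq d-1$. Take $\phi$ and $x$ from Lemma \ref{energy}. Some component of the $C^1$ map $(\Omega\phi)*\nu$ has non-zero gradient at $x$, and it vanishes on $\supp\nu$. So near $x$ the support lies in a $C^1$ hypersurface $\Sigma$.

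The growth bound now forces $s=d-1$, and $\nu=f\Hm^{d-1}|_\Sigma$ near $x$, with $f$ bounded and not almost everywhere zero. At a Lebesgue point where $f>0$, the tangent measure is flat.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

The remaining ingredient does not require \eqref{range}.

\begin{prop}\label{leger}
Let $\Omega$ be a smooth monotone kernel and $s=n\in\Z$. Let $\mu$ be a finite measure. Suppose that, for $\mu$-almost every $a$, we have $\overline D_\mu(a)<\infty$, the principal value exists at $a$, and $\Tan(\mu,a)$ contains a flat measure. Then $\mu$ is $n$-rectifiable.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume $(\SLA)$. If $\overline D_\mu(a)\in(0,\infty)$, then $\Tan(\mu,a)$ contains a non-zero measure. For almost every such $a$, Lemma \ref{tan} and Proposition \ref{flat} show that $s\in\Z$ and that $\Tan(\mu,a)$ contains a flat measure. This proves (1), since zero density clearly implies $(\SLA)$.

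The existence of principal values implies $(\SLA)$, so Proposition \ref{leger} gives the forward implication in (2). The converse is part of Theorem \ref{CZ}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{leger}]
Suppose that $\mu$ is not rectifiable. Then some Borel set of positive measure meets every $n$-rectifiable set in a $\mu$-null set. Inside it choose $E$ as in Lemma \ref{tan}. By Egorov's theorem we may also assume that \eqref{pv} converges uniformly on $E$.

Fix a density point $a\in E$ at which the hypotheses and the conclusions of Lemma \ref{tan} hold, and put $\T=\Tan(\mu,a)$. By Remark \ref{refl}, the flat members of $\T$ have the form $c\Hm^n|_W$ with $W$ a linear subspace. Choose one with $c$ maximal. After multiplying $\mu$ by a constant, we may assume that it is $\nu_0=\Hm^n|_V$. We write $x=x'+x^\perp$ with $x'\in V$ and $x^\perp\in V^\perp$.

Take $t_j\to0$ with $\mu_{a,t_j}\to\nu_0$. If $\eta_j\to0$ slowly enough, then
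$$m=\mu_{a,t_j},\qquad X=\{x: a+t_jx\in E,\ |x|\leq10,\ |x^\perp|\leq\eta_j\}$$
satisfy $m(B(0,10)\setminus X)\to0$. We suppress the dependence of $m$ and $X$ on $j$. Note that $m(B(x,r))\lesssim r^n$ for $x\in X$ and $r\leq r_0/t_j$.

Fix a small $\alpha>0$. Below, $j$ is large in terms of $\alpha$, and $o(1)$ refers to $j\to\infty$, uniformly in all points, radii and indices. Implicit constants depend on neither $\alpha$ nor $j$. We shall construct a function $A:V\to V^\perp$ such that
$$\alpha^2\lesssim\int_{B_V(0,1)}|\nabla A|^2\lesssim\alpha^{9/4},$$
which is impossible for small $\alpha$.

\medskip\noindent\textbf{1.} \emph{The stopping time.} Put $\bQ(\nu)=\int z\otimes z\,\phi_0(z)\,d\nu(z)$ and
$$\Phi(\nu)=|\bQ(\nu)-\bQ(\nu_0)|+|\bM(\nu)-\bM(\nu_0)|.$$
If $\nu=c\Hm^n|_W$ with $c\leq1$ and $W$ linear, then $\bQ(\nu)$ is a fixed multiple of $cP_W$, and $\bM(\nu)$ is a Lipschitz function of $(c,P_W)$. For such $\nu$, therefore,
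\begin{equation}\label{Phi}
\Phi(\nu)\approx|\bQ(\nu)-\bQ(\nu_0)|\approx|c-1|+|P_W-P_V| .
\end{equation}

For $x\in X$, let $h(x)$ be the largest $r\in(0,1]$ with $\Phi(m_{x,r})\geq\alpha$, and let $h(x)=0$ if there is none. The measure $m$ has no atoms, so $\Phi(m_{x,r})$ is continuous in $(x,r)$. Since $m\to\nu_0$, we have $\sup_Xh=o(1)$. In particular $\Phi(m_{x,h(x)})=\alpha$ whenever $h(x)>0$. Call $(x,r)$ \emph{good} if $x\in X$, $0<r\leq1$ and $r\geq h(x)$.

\begin{claim}\label{good}
To each good pair $(x,r)$ one can attach a number $c\in[\frac12,1]$ and an $n$-dimensional subspace $W$ with $|P_W-P_V|\lesssim\alpha$, so that $\rho(m_{x,r},c\Hm^n|_W)=o(1)$, and every $y\in X$ with $|y-x|\leq100r$ lies within $o(r)$ of $x+W$.
\end{claim}

To prove this, it suffices by compactness to examine a limit $\nu$ of $m_{x_j,r_j}$, for good pairs $(x_j,r_j)$ with $j\to\infty$. By Lemma \ref{tan}(2), $\nu\in\T$. If $r_j$ does not tend to $0$, then $\nu=\nu_0$. Otherwise $\Phi(\nu_{0,R})\leq\alpha$ for all $R\geq1$. For small $\alpha$, all matrices within $\alpha$ of $\bM(\nu_0)$ have rank at least $d-n$, so $\nu$ is flat by Lemma \ref{liou}.

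Thus $\nu=c\Hm^n|_W$, where $c\leq1$ by the choice of $\nu_0$. The other bounds on $c$ and $W$ follow from \eqref{Phi}. If $y_j\in X$ and $(y_j-x_j)/r_j\to z$, then $\nu_{z,1}\in\T$, again by Lemma \ref{tan}(2). So $z$ is a symmetric point of $\nu$, and $z\in W$. This proves the claim.

\smallskip
Applying the claim with $r=\max(h(x),|x-y|/20)$, we obtain
\begin{equation}\label{cone}
|x^\perp-y^\perp|\leq|x'-y'|+h(x)\qquad(x,y\in X).
\end{equation}
So $\{h=0\}$ lies on a Lipschitz graph, and is $m$-null by the choice of $E$. Choose $\tau\in(0,1/j)$ with $m(\{h<\tau\})<1/j$.

\medskip\noindent\textbf{2.} \emph{The graph.} For $p\in V$ put
$$\delta(p)=\inf_{x\in X}\bigl(|p-x'|+\max(h(x),\tau)\bigr).$$
This function is $1$-Lipschitz, is at least $\tau$, and is $o(1)$ on $U=B_V(0,9)$. The Whitney construction gives finitely many points $p_i\in U$ and a smooth partition of unity $(\varphi_i)$ on $U$ with the following properties, where $\delta_i=\delta(p_i)$. The function $\varphi_i\geq0$ is supported in $B_i=B_V(p_i,\delta_i/2)$, the balls $B_i$ have bounded overlap, $\int\varphi_i\approx\delta_i^n$, and $|\nabla^l\varphi_i|\lesssim\delta_i^{-l}$ for $l\leq2$.

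Choose $x_i\in X$ with $|p_i-x_i'|+h(x_i)\leq2\delta_i$. The pair $(x_i,2\delta_i)$ is good. Let $c_i$ and $W_i$ be attached to it, and write $x_i+W_i$ as the graph of an affine map $A_i:V\to V^\perp$. Then $|\nabla A_i|\lesssim\alpha$.

If $B_i$ meets $B_k$, then $\delta_i\approx\delta_k$, and $|x_i-x_k|\lesssim\delta_i$ by \eqref{cone}. The two flat measures then approximate $m$ at comparable places and scales. Hence $|A_i-A_k|=o(\delta_i)$ on $B_i$, and $|\nabla A_i-\nabla A_k|=o(1)$.

Let $A$ be $\sum_i\varphi_iA_i$ multiplied by a fixed function in $C_c^\infty(U)$ that equals $1$ on $B_V(0,8)$. Differentiating, and using $\sum_i\varphi_i=1$, we get
\begin{equation}\label{Abounds}
\|A\|_\infty=o(1),\quad\|\nabla A\|_\infty\lesssim\alpha,\quad|\nabla^2A|=o(1/\delta)\text{ on }B_V(0,8).
\end{equation}
Let $I=\{i:|p_i|\leq6\}$. For $i\in I$ we have $|A-A_i|=o(\delta_i)$ on $B_i$. Also, by \eqref{cone} and Claim \ref{good},
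\begin{equation}\label{near}
|y-x_i|\leq7\delta_i\ \text{ and }\ |y^\perp-A(y')|=o(\delta_i)\quad\text{if }y\in X,\ y'\in B_i .
\end{equation}
Put $\gamma(p)=p+A(p)$, and let $\sigma$ be the image under $\gamma$ of Lebesgue measure on $V$.

\medskip\noindent\textbf{3.} \emph{Comparison of $m$ with $\sigma$.} Fix a Lipschitz function $\beta$ with $1_{B(0,8)}\leq\beta\leq1_{B(0,9)}$. For $i\in I$ define
$$dm_i(y)=\varphi_i(y')\beta\Bigl(\frac{y-x_i}{\delta_i}\Bigr)dm(y),\qquad d\sigma_i(y)=\varphi_i(y')\,d\sigma(y),$$
and set $g_i=\|m_i\|/\|\sigma_i\|$ and $b_i=m_i-g_i\sigma_i$.

Let $J_i=1+O(\alpha^2)$ be the area element of the graph of $A_i$. After rescaling by $\delta_i$, both $m_i$ and $c_iJ_i\sigma_i$ are weakly $o(1)$-close to $c_i\varphi_i\Hm^n|_{x_i+W_i}$. Hence
$$g_i=c_iJ_i+o(1)\leq1+C\alpha^2.$$
As $b_i$ has total mass zero, the Arzel\`a--Ascoli theorem also gives
\begin{equation}\label{bi}
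\Bigl|\int f\,db_i\Bigr|\leq o(\delta_i^{n+1})\Lip\bigl(f|_{\{y\,:\,y'\in B_i\}}\bigr).
\end{equation}

By \eqref{near}, the measure $\sum_Im_i\leq m$ agrees with $m$ on $X\cap B(0,6-o(1))$. Its mass is therefore at least $|B_V(0,6)|-o(1)$, so $\sum_I(g_i-1)\|\sigma_i\|\geq-o(1)$. Together with $g_i-1\leq C\alpha^2$, this gives $\sum_I|g_i-1|\,\|\sigma_i\|\lesssim\alpha^2$. We conclude that
\begin{equation}\label{decomp}
m=\sigma+\sum_{i\in I}b_i+e\quad\text{in }B(0,5),\qquad\|e\|\lesssim\alpha^2,
\end{equation}
where $e$ is the restriction to $B(0,5)$ of $(m-\sum_Im_i)+\sum_I(g_i-1)\sigma_i$.

\medskip\noindent\textbf{4.} \emph{The lower bound.} Let $x\in X\cap B(0,\frac12)$ satisfy $r=h(x)\geq\tau$. Claim \ref{good} and \eqref{Phi} give
$$|\bQ(m_{x,r})-\bQ(\nu_0)|\gtrsim\alpha.$$
Insert \eqref{decomp} into the left side. Since $\delta(x')\leq r$, each $B_i$ that meets $B_V(x',r)$ has $\delta_i\leq4r$. By \eqref{bi} and bounded overlap, the $b_i$ contribute $o(1)$ in total. The measure $e$ contributes at most $Cr^{-n}|e|(B(x,r))$. By \eqref{near} and Morrey's inequality,
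\begin{align*}
|\bQ(\sigma_{x,r})-\bQ(\nu_0)|&\lesssim\sup_{B_V(x',r)}\frac{|A-x^\perp|}{r}\\
&\lesssim o(1)+\Bigl(\frac1{r^n}\int_{B_V(x',r)}|\nabla A|^{n+1}\Bigr)^{1/(n+1)} .
\end{align*}
One of the last two contributions is at least a fixed multiple of $\alpha$. As $|\nabla A|\lesssim\alpha$, in either case
$$r^n\lesssim\alpha^{-1}|e|(B(x,r))+\alpha^{-2}\int_{B_V(x',r)}|\nabla A|^2 .$$

Choose a disjoint subfamily of the balls $B_V(x',r)$ whose five-fold dilates cover all of them. By \eqref{cone}, the part of $X$ lying over $B_V(x',5r)$ is contained in $B(x,11r)$, and so has measure $O(r^n)$. The points $x$ under consideration have total measure $|B_V(0,\frac12)|-o(1)$. Summing over the subfamily gives $1\lesssim\alpha+\alpha^{-2}\int_{B_V(0,1)}|\nabla A|^2$. For small $\alpha$, this means that
\begin{equation}\label{lower}
\int_{B_V(0,1)}|\nabla A|^2\gtrsim\alpha^2 .
\end{equation}

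\medskip\noindent\textbf{5.} \emph{The singular integral of $\sigma$ is small.} For $0<t\leq\frac12$ let
$$K_t(z)=K(z)(\chi(z/t)-\chi(z)).$$
This function is odd, vanishes outside $B(0,2)$, and satisfies $|\nabla K_t(z)|\lesssim(t+|z|)^{-n-1}$. The uniform convergence of \eqref{pv} on $E$ gives $K_t*m=o(1)$ on $X$, uniformly in $t$. For $p\in B_V(0,2)$ and a signed measure $\lambda$, put
$$T\lambda(p)=K_{\delta(p)/4}*\lambda(\gamma(p)).$$

First, $Tm=o(1)$. Indeed, let $p\in B_i$ and $t=\delta(p)/4$. The function
$$f(y)=K_t(\gamma(p)-y)-K_t(x_i-y)$$
is $O(\delta_i(\delta_i+|y-x_i|)^{-n-1})$ and has Lipschitz constant $O(\delta_i^{-n-1})$. By Claim \ref{good} and the growth of $m$, the integral $\int f\,dm$ differs by $o(1)$ from $c_i\int_{x_i+W_i}f\,d\Hm^n$. The latter is $o(1)$, because $K_t$ is odd and $\gamma(p)$ lies within $o(\delta_i)$ of the plane $x_i+W_i$. Since $K_t*m(x_i)=o(1)$, the assertion follows.

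Second, $\delta(p)+|p-q|\gtrsim\delta_i+|p-p_i|$ for all $p\in V$ and $q\in B_i$. So \eqref{bi} gives
$$|Tb_i(p)|\leq o(\delta_i^{n+1})(\delta_i+|p-p_i|)^{-n-1}.$$
As $\sum_I\delta_i^n\lesssim1$, the function $\sum_I|Tb_i|$ has integral $o(1)$.

Third, $|Te(p)|\lesssim K_*e(\gamma(p))$. By Theorem \ref{CZ}, the set where $|Te|>\alpha^{3/2}$ has measure $O(\alpha^{1/2})$.

Combining these three facts with \eqref{decomp}, we obtain
\begin{equation}\label{Tsigma}
|\{p\in B_V(0,2):|T\sigma(p)|>3\alpha^{3/2}\}|\lesssim\alpha^{1/2}.
\end{equation}

\medskip\noindent\textbf{6.} \emph{The upper bound.} For $p\in B_V(0,2)$ we have
\begin{equation}\label{Tpv}
T\sigma(p)=\text{p.v.}\int_{|q-p|<1/2}K(\gamma(p)-\gamma(q))\,dq+o(1).
\end{equation}
To see this, note that on $\frac12\leq|q-p|\leq2$ we may replace $A$ by $0$ at a cost of $o(1)$, and that part of the integral then vanishes by oddness. The inner truncation affects only $|q-p|\leq\delta(p)/2$. Pairing $q=p+v$ with $q=p-v$ and using \eqref{Abounds}, we bound its effect by
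$$\frac{o(1)}{\delta(p)}\int_{|v|\leq\delta(p)/2}|v|^{1-n}\,dv=o(1).$$

For $v\in V$ and $u\in V^\perp$ with $|u|\leq C|v|$, Taylor's formula gives
$$K(v+\alpha u)=K(v)+\alpha\,\frac{D\Omega(v)u}{|v|^{n+1}}+\alpha^2k^\alpha(v+u).$$
Using an even angular cut-off, we extend $k^\alpha$ to an odd kernel, homogeneous of degree $-n$, whose derivatives on the sphere are bounded independently of $\alpha$. Insert this expansion into \eqref{Tpv}, with $v=p-q$ and $u=(A(p)-A(q))/\alpha$.

The first term integrates to zero. The third contributes $O(\alpha^2)$ in $L^2(B_V(0,2))$, by Theorem \ref{CZ} on the graph of $A/\alpha$. Here we use that changing the shape of the truncation, and enlarging the domain to $B_V(0,3)$, alters the integral of $k^\alpha$ by $O(1)$. Since $\|A\|_\infty=o(1)$, the second term gives $\mathcal LA(p)+o(1)$, where
$$\mathcal Lf(p)=\text{p.v.}\int_V\frac{D\Omega(v)\,(f(p)-f(p-v))}{|v|^{n+1}}\,dv .$$
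By \eqref{Tsigma} and Chebyshev's inequality, $|\mathcal LA|\lesssim\alpha^{3/2}$ on $B_V(0,2)$ outside a set of measure $O(\alpha^{1/2})$.

The operator $\mathcal L$ is a Fourier multiplier with symbol
$$\ell(\xi)=\int_V\frac{1-\cos(\xi\cdot v)}{|v|^{n+1}}\,D\Omega(v)\,dv .$$
This symbol is one-homogeneous and smooth away from $0$. By the Mikhlin theorem, $\|\mathcal LA\|_4\lesssim\|\nabla A\|_4\lesssim\alpha$. H\"older's inequality on the exceptional set now gives
$$\int_{B_V(0,2)}|\mathcal LA|^2\lesssim\alpha^3+\alpha^2\alpha^{1/4}\lesssim\alpha^{9/4}.$$

By \eqref{inf}, $u\cdot\ell(\xi)u\gtrsim|\xi||u|^2$ for $u\in V^\perp$. Hence $\|\nabla f\|_2\lesssim\|\mathcal Lf\|_2$ for $f\in C_c^\infty(V;V^\perp)$. Fix $\zeta\in C_c^\infty(B_V(0,2))$ equal to $1$ on $B_V(0,1)$. Since $\ell$ is Lipschitz, the commutator of $\mathcal L$ with multiplication by $\zeta$ has norm on $L^2$ at most $C\int|\xi||\widehat\zeta(\xi)|\,d\xi$. Therefore
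$$\int_{B_V(0,1)}|\nabla A|^2\lesssim\|\mathcal L(\zeta A)\|_2^2\lesssim\|\zeta\mathcal LA\|_2^2+\|A\|_2^2\lesssim\alpha^{9/4}.$$
For small $\alpha$ this contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{cubic}

\subsection{A compact symmetric surface}
Identify $\R^5$ with the symmetric $3\times3$ matrices of trace zero, with the Hilbert--Schmidt norm. For such a matrix $x$, define a cubic form on $\R^3$ by $q_x(v)=\det(v,xv,x^2v)$, and put
$$\Pi(x)=(\det x,\ q_x).$$
This is a homogeneous cubic polynomial in $x$. It is equivariant under $SO(3)$, since $q_{RxR^{-1}}(Rv)=q_x(v)$.

If $x$ is diagonal with entries $\lambda_i$, then $q_x(v)=v_1v_2v_3\prod_{i<k}(\lambda_k-\lambda_i)$. A non-zero $x$ with $\det x=0$ has distinct eigenvalues $\lambda,-\lambda,0$. So $\Pi$ vanishes only at the origin.

The Laplacian of $\Pi$ is an equivariant linear map defined on an irreducible representation of dimension $5$. The target is a sum of irreducible representations of dimensions $1$, $3$ and $7$. By Schur's lemma, $\Pi$ is harmonic.

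Consider the Veronese surface
$$\Gamma=\{e\otimes e-\tfrac13I:e\in\Sph^2\}\subset B(0,0.9),$$
and let $\sigma$ be the image on $\Gamma$ of the uniform probability measure on $\Sph^2$. We have $|e\otimes e-f\otimes f|^2=2-2(e\cdot f)^2$. Hence $\sigma(B(x,r))\approx r^2$ for $x\in\Gamma$ and $r\leq1$, and spheres centered on $\Gamma$ are $\sigma$-null.

\begin{lemma}\label{veronese}
For all $x\in\Gamma$ and $\eps>0$, $\int_{|x-y|>\eps}K(x-y)\,d\sigma(y)=0$.
\end{lemma}

\begin{proof}
Let $x=e\otimes e-\frac13I$. For $y\in\Gamma$ the matrix $x-y$ has rank at most two, so the first component of the integrand vanishes. The second component of the integral is a cubic form that is invariant under all rotations preserving $\{\pm e\}$. Invariance under rotations about $e$ shows that it equals $c_1(v\cdot e)^3+c_2(v\cdot e)|v|^2$. A half-turn sending $e$ to $-e$ changes the sign of this form, so it is zero.
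\end{proof}

\subsection{The iteration}
Fix $s\in(0,2)$. For small $b>0$, take a maximal $b$-separated set of points $p\in\Gamma$. Partition $\Gamma$ into Borel sets $\Gamma_p$ with $\Gamma\cap B(p,b/2)\subset\Gamma_p\subset B(p,b)$. Put $w_p=\sigma(\Gamma_p)\approx b^2$, and let $Q_p$ be the closed ball of radius $w_p^{1/s}$ about $p$.

Since $s<2$, these radii are less than $b/10$ when $b$ is small. The balls then lie in $B(0,1)$, at mutual distances greater than $b/2$. Let $\lambda$ be any probability measure with $\lambda(Q_p)=w_p$ for all $p$. For $x\in Q_p$ we have
\begin{equation}\label{twogrowth}
\lambda(B(x,r)\setminus Q_p)\lesssim r^2\qquad(r>0).
\end{equation}
We claim that
\begin{equation}\label{onestep}
\sup_{\lambda,\ p,\ x\in Q_p,\ \eps>0}\ \Bigl|\int_{\{y\notin Q_p\,:\,|x-y|>\eps\}}K(x-y)\,d\lambda(y)\Bigr|\to0\quad\text{as }b\to0 .
\end{equation}
By \eqref{twogrowth}, the region $|x-y|\leq\eta$ contributes $O(\eta^{2-s})$. So it suffices to treat $\eps\in[\eta,2]$ for fixed $\eta>0$. Along any sequence with $b\to0$, we may assume that $x$ tends to a point of $\Gamma$ and that $\eps$ converges. Also $\lambda\to\sigma$. Since the limiting sphere is $\sigma$-null, the integral tends to the one in Lemma \ref{veronese}. This proves \eqref{onestep}.

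Choose small $b_k\to0$ so that the supremum in \eqref{onestep} is at most $2^{-k}$ for $b=b_k$. The closed unit ball is the only ball of generation $0$. Inside each ball of generation $k-1$, place the homothetic image of the configuration for $b_k$. These images are the balls of generation $k$. Since $\sum_pw_p=1$, there is a probability measure $\mu$ that gives mass $\ell^s$ to each of our balls of radius $\ell$.

Let $x\in\supp\mu$, and let $Q^k$ be the ball of generation $k$ that contains it, with radius $\ell_k$. Then $\overline D_\mu(x)\geq2^{-s}$. If $\ell_k\leq r<\ell_{k-1}$, the separation of the balls and \eqref{twogrowth} give
$$\mu(B(x,r))\leq\ell_k^s+C\ell_{k-1}^s(r/\ell_{k-1})^2\lesssim r^s .$$
Next,
$$\int_{|x-y|>\eps}K(x-y)\,d\mu(y)=\sum_{k\geq1}\int_{\{y\in Q^{k-1}\setminus Q^k\,:\,|x-y|>\eps\}}K(x-y)\,d\mu(y).$$
By scaling, the $k$th term is at most $2^{-k}$ in absolute value. It is independent of $\eps$ once $\eps$ is small. So the principal value exists at $x$.

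Finally, for $r=b_k\ell_{k-1}/4$ we have $\mu(B(x,r))/r^s\lesssim b_k^{2-s}$. Thus $\underline D_\mu=0$ on $\supp\mu$. If $s=1$, then $\mu\ll\Hm^1$, so $\mu$ has positive density at $\mu$-almost every point of any $1$-rectifiable set. Every such set is therefore $\mu$-null. This proves Theorem \ref{thmC}.\qed

\appendix
\section{Diffeomorphisms of the circle}\label{circle}

Composing $\Omega$ on the left with an orthogonal map affects neither $(\SLA)$ nor the existence of \eqref{pv}. So Corollary \ref{corplane} follows from Theorem \ref{thmB} and the next statement.

\begin{prop}
If $\Omega$ restricts to an odd $C^1$ diffeomorphism of $\Sph^1$, then $O\Omega$ is monotone for some orthogonal map $O$.
\end{prop}

\begin{proof}
After a reflection, $\Omega(e^{it})=e^{i\vartheta(t)}$, where $\vartheta'>0$ and $\vartheta(t+\pi)=\vartheta(t)+\pi$. The function $g(t)=\vartheta(t)-t$ is $\pi$-periodic. If $0<t-u<\pi$, then $0<\vartheta(t)-\vartheta(u)<\pi$. So the oscillation of $g$ is less than $\pi$, and after a rotation $\max|g|<\pi/2$. For $0\leq t-u\leq\pi$,
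\begin{align*}
(\Omega(e^{it})-\Omega(e^{iu}))\cdot(e^{it}-e^{iu})&=4\sin\frac{\vartheta(t)-\vartheta(u)}2\,\sin\frac{t-u}2\,\cos\frac{g(t)+g(u)}2\\
&\gtrsim(t-u)^2,
\end{align*}
which gives \eqref{mono}.
\end{proof}

\end{document}
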